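\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1.25in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\maB{\mathcal B}
\def\maD{\mathcal D}
\def\maF{\mathcal F}
\def\maP{\mathcal P}
\def\maR{\mathcal R}
\def\st{\operatorname{st}}
\def\id{\operatorname{id}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title{The exactness problem for holonomy groupoids\\ Smooth Hausdorff counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every codimension $q\geq 2$, we construct a minimal $C^\infty$ foliation of a closed manifold whose holonomy groupoid is Hausdorff and whose reduced $C^*$-algebra is not exact. This groupoid is therefore not amenable at infinity. The foliation has an invariant transverse volume, and none of the holonomy covers of its leaves has property A. For the proof, we show that every finitely generated RFRS group acts topologically freely on any closed oriented surface by area preserving diffeomorphisms, and we construct a non-exact group to which this applies.
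\end{abstract}

\section{Introduction}

This paper deals with the following question: is the $C^*$-algebra of a smooth foliation of a closed manifold exact as soon as the holonomy groupoid is Hausdorff? We show that the answer is negative in every codimension $q\geq 2$. To our knowledge, the answer was not known in any positive codimension.

For a finitely generated group $\Gamma$, the exactness of $C^*_r\Gamma$ is equivalent to Yu's property A, and also to the existence of an amenable action on a compact space \cite{HR,Oz}. By a theorem of Higson \cite{Hi}, it implies the injectivity of the Baum-Connes map, hence the Novikov conjecture. Linear groups are exact \cite{GHW}. Non-exact groups were first obtained by Gromov \cite{Gr}, and Osajda later produced residually finite ones \cite{Os2}. These groups are given by presentations, and their constructions provide no smooth actions. Much less is known about groups of diffeomorphisms than about linear groups, see the discussion in \cite{GWY}.

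The corresponding theory for locally compact Hausdorff groupoids is due to Anantharaman-Delaroche \cite{AD}. Such a groupoid $G$ is \emph{amenable at infinity} when it acts amenably on a space with proper anchor map, and it is \emph{exact} when the reduced crossed product by $G$ preserves short exact sequences. In the presence of a Haar system, one has
\begin{equation}\label{Implications}
G\text{ amenable at infinity}\ \Longrightarrow\ G\text{ exact}\ \Longrightarrow\ C^*_rG\text{ exact}.
\end{equation}
Moreover, Higson's theorem extends to \'etale groupoids which are strongly amenable at infinity \cite{BP}. One would like to apply this to the holonomy groupoid $G$ of a foliation $(M,\maF)$, whose reduced $C^*$-algebra is the Connes algebra $C^*(M,\maF)$ \cite{Co}, since foliations are part of the original setting of the Baum-Connes conjecture \cite{BC}.

The known non-exact groupoids do not decide our question. The bundles of groups of Higson, Lafforgue and Skandalis \cite{HLS} are not groupoids of germs, and their counterexample to the Baum-Connes conjecture for foliations relies on a non-Hausdorff holonomy groupoid. The Hausdorff condition is a serious constraint. For the suspension of a faithful action on a connected manifold, it means that the action is \emph{topologically free}: no non-trivial element fixes pointwise a non-empty open set. This rules out the usual way of imposing relations among diffeomorphisms, which is to give them disjoint supports. Our main result is the following.

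\begin{theorem}\label{Main}
Let $q\geq2$ and let $B$ be the closed oriented surface of genus $65$. There exists a $C^\infty$ foliation $\maF$ of codimension $q$ on $M=B\times\T^q$ such that:
\begin{enumerate}
\item all the leaves are dense, and there is a holonomy invariant transverse volume form;
\item the holonomy groupoid $G$ is Hausdorff;
\item the $C^*$-algebra $C^*(M,\maF)$ is simple and not exact, so that $G$ is neither exact nor amenable at infinity;
\item no holonomy cover of a leaf has property A.
\end{enumerate}
\end{theorem}

The dynamical part of the proof works for Agol's class of RFRS groups \cite{Ag}, see Definition \ref{RFRS}. This class contains a finite index subgroup of every right-angled Artin or Coxeter group.

\begin{theorem}\label{Actions}
Let $\Gamma$ be a finitely generated RFRS group and let $\Sigma$ be a closed connected surface with an area form. Then $\Gamma$ has topologically free actions on $\Sigma$ by area preserving $C^\infty$ diffeomorphisms, arbitrarily $C^\infty$-close to the trivial action.
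\end{theorem}

Faithful smooth actions of right-angled Artin groups on surfaces are well known \cite{Ka,Ko}, but they use disjoint supports and are not topologically free. Ours are limits of actions with nested periodic domains, in the spirit of Anosov and Katok \cite{AK}. The main point is to create such domains inside the twist regions left by the earlier steps. We do it with an elementary, integrable version of the periodic spots studied by Gelfreich and Turaev \cite{GT}.

The finite quotients in \cite{Os2} come from the theorems of Wise and Agol and need not be solvable, so Theorem \ref{Actions} cannot be applied to those groups directly. We prove instead:

\begin{theorem}\label{Groups}
There exists a non-exact group $Q$ which is generated by $64$ involutions and is residually a finite $2$-group. Moreover, $Q$ is the quotient of a non-exact RFRS group with $64$ generators by an abelian normal subgroup.
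\end{theorem}

The general plan here is that of Gromov and Osajda \cite{Gr,Os1,Os2}: randomly labelled graphs of large girth are placed one after the other in a Cayley graph, the finite quotients already built being preserved, and Willett's criterion \cite{Wi} gives non-exactness. Walls coming from mod $2$ homology covers were used for related purposes in \cite{AGS,AO}. We replace small cancellation theory by homomorphisms to right-angled Coxeter groups generated by walls, as in the work of Haglund and Wise \cite{HW}. This keeps all the finite quotients within the class of $2$-groups.

Our method leaves open the cases of codimension one and of real analytic foliations. We also do not claim that our foliations violate the Baum-Connes conjecture.

\tableofcontents

\medskip

{\bf Preliminaries and notations.} For a finite graph $X$, we denote by $v(X)$ and $e(X)$ its numbers of vertices and edges. A finite simple graph $L$ is identified with its vertex set, $d_L$ is its path distance (infinite between components), and $\st(v)$ is the ball of radius one around $v$. The right-angled Coxeter group $W_L$ is generated by the involutions $v\in L$, subject to the commutation of adjacent vertices. For $P\subset L$, the subgroup generated by $P$ is $W_P$. A \emph{reflection} is a conjugate of a vertex. A subgroup of $W_L$ is called \emph{good} if it is normal, invariant under the automorphisms of $L$, and of index a power of $2$.

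A group is exact when its reduced $C^*$-algebra is. Exactness of $C^*$-algebras passes to subalgebras, to quotients (Kirchberg) and to stably isomorphic algebras, see \cite{BO}. Diffeomorphisms, and their convergence, are always understood in the $C^\infty$ sense.

\section{A non-exact RFRS group}

This section is devoted to Theorem \ref{Groups}. The facts about Coxeter groups that it requires are collected in Appendix \ref{AppendixA}.

\subsection{Markings and forbidden words}

Fix a set $S$ with $64$ elements and set $\Lambda=\langle S\mid s^2=1,\ s\in S\rangle$. A \emph{word} will mean a reduced word in $S$, that is, an element of $\Lambda$. Words label the segments of the Cayley tree of $\Lambda$.

\begin{definition}[Marking]
A marking consists of a finite simple graph $L$, a finite $2$-group $\Phi$ acting on $L$, and a homomorphism
$$
\varphi:\Lambda\longrightarrow W_L\rtimes\Phi\quad\text{ of the form }\quad\varphi(s)=w_s\,\bar s\quad (s\in S),
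$$
where $w_s\in L$ and where $\bar s\in\Phi$ fixes $w_s$. The induced homomorphism $\Lambda\to\Phi$ is denoted by $\bar\varphi$, or by $\gamma\mapsto\bar\gamma$.
\end{definition}

The \emph{trace} of a word $\gamma=s_1\cdots s_n$ is the sequence of vertices $v_i=(\bar s_1\cdots\bar s_{i-1})\cdot w_{s_i}$, so that $\varphi(\gamma)=v_1\cdots v_n\,\bar\gamma$. The trace of a subword is a $\Phi$-translate of the corresponding part of the trace. To the edge $\{\alpha,\alpha s\}$ of the Cayley tree we attach the reflection $\varphi(\alpha)w_s\varphi(\alpha)^{-1}$, called its \emph{wall}. It does not depend on the orientation, since $\varphi(s)$ commutes with $w_s$. The walls of $\gamma$ are those of the segment from $1$ to $\gamma$:
$$
h_i=v_1\cdots v_{i-1}\,v_i\,v_{i-1}\cdots v_1,\qquad 1\leq i\leq n.
$$

We now describe how to pass from a marking to a new one. Let $\maP_0$ be the family of all singletons and edges of $L$. Choose a good subgroup $N\subset W_L$ and a $\Phi$-invariant family $\maP\supset\maP_0$ of subsets of $L$. On the set $\maR$ of reflections, write $h\sim h'$ when
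\begin{equation}\label{Relation}
h=xvx^{-1}\ \text{ and }\ h'=(xy)v'(xy)^{-1}\quad\text{ for some }x\in W_L,\ P\in\maP,\ v,v'\in P,\ y\in W_P.
\end{equation}
This relation is reflexive, symmetric, and invariant under conjugation by $W_L\rtimes\Phi$. Let $L'$ be the finite set of $N$-conjugacy classes $[h]$ of reflections, two distinct classes being adjacent when they have related representatives. The finite $2$-group $\Phi'=(W_L\rtimes\Phi)/N$ acts on the graph $L'$.

\begin{lemma}\label{Refinement}
The formula $\varphi'(s)=[w_s]\cdot(\varphi(s)N)$ defines a marking $\varphi':\Lambda\to W_{L'}\rtimes\Phi'$, called the refinement of $\varphi$ by $(N,\maP)$. The $\varphi'$-trace of a word with $\varphi$-walls $h_i$ is the sequence $[h_i]$, and
$$
\ker\varphi\subset\ker\varphi'\subset\ker\bar\varphi'\subset\ker\bar\varphi.
$$
\end{lemma}

\begin{proof}
Set $\theta(v)=[v]\cdot(vN)$ for $v\in L$, and $\theta(f)=fN$ for $f\in\Phi$. Since $vN$ fixes $[v]$, the element $\theta(v)$ is an involution. If $u,v$ are adjacent, then $[u]$ and $[v]$ commute and are fixed by $uN$ and $vN$, so $\theta(u)$ and $\theta(v)$ commute. Finally $\theta(f)\theta(v)\theta(f)^{-1}=\theta(f\cdot v)$. Thus $\theta$ extends to a homomorphism $W_L\rtimes\Phi\to W_{L'}\rtimes\Phi'$, and $\varphi'=\theta\circ\varphi$. The other assertions follow from $\bar\varphi'(\gamma)=\varphi(\gamma)N$ and $N\subset W_L$.
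\end{proof}

\begin{definition}[Forbidden set]
A forbidden set is a finite set $\maB$ of words of length at least $2$, closed under inversion, none of which is a proper subword of another. Its mass is
$$
m(\maB)=\sum_{\beta\in\maB}16^{-|\beta|}.
$$
A word is admissible if it has no subword in $\maB$. It is $2$-admissible if it is the concatenation of two, possibly empty, admissible words.
\end{definition}

Both classes are stable under subwords and inversion. All words of length at most $2$, and all words of $\maB$, are $2$-admissible.

\begin{definition}[Separated marking]\label{Separated}
Let $\ell\geq1$ be an integer. A marking is $\ell$-separated for $\maB$ if the trace $(v_i)$ of any $2$-admissible word satisfies
\begin{enumerate}
\item[(a)] $v_i\neq v_j$ whenever $0<j-i\leq2\ell$;
\item[(b)] $d_L(v_i,v_j)\geq3$ whenever $\ell\leq j-i\leq2\ell$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Straight}
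Let $\varphi$ be $\ell$-separated for $\maB$, and let $v_1,\ldots,v_n$ be the trace of a $2$-admissible word.
\begin{enumerate}
\item The expression $v_1\cdots v_n$ is reduced in $W_L$. Hence the edges of any segment with $2$-admissible label have distinct walls.
\item If $v_1\cdots v_n\in W_{P_1}\cdots W_{P_k}$ and $n>k(r+2\ell)$, then one of the sets $P_p$ contains $r$ consecutive terms of the trace.
\item Any refinement of $\varphi$ by a pair $(N,\maP_0)$ is again $\ell$-separated for $\maB$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $v_i=v_j$ for some $i<j$, and all the letters in between commute with $v_i$. By (a) we have $j-i>2\ell$, and by (b) the letter $v_{i+\ell}$ does not commute with $v_i$.

(2) By the deletion condition, our element has a reduced expression $a_1\cdots a_k$ in which $a_p$ only uses letters of $P_p$. It is obtained from $v_1\cdots v_n$ by exchanges of consecutive commuting letters. Say that the $i$-th letter ends up in $a_{p(i)}$. Non-commuting letters keep their order, so (b) gives $p(i)\leq p(j)$ for $\ell\leq j-i\leq2\ell$. By transitivity, this holds whenever $j-i\geq\ell$. Among the $k+1$ positions $i_t=1+t(r+2\ell)$, $0\leq t\leq k$, two consecutive ones thus have the same value of $p$. Then $p$ is constant on the corresponding interval $[i_t+\ell,i_{t+1}-\ell]$.

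(3) Each reflection is conjugate in $W_L$ to a unique vertex. This gives a map $L'\to L$ which sends traces to traces. When $\maP=\maP_0$, it does not increase distances.
\end{proof}

\subsection{Random subgraphs of large girth}

Let $\psi:\Lambda\to W_{L_1}\rtimes\Psi$ be a marking. We denote by $Z$ the graph with vertex set $\Psi$ and with an edge $\{x,x\bar s\}$ labelled $s$, for $x\in\Psi$ and $s\in S$. For $T\subset L_1$, let $Z_T$ be the subgraph with the same vertices and with those edges for which $x\cdot w_s\in T$. A word labels a path of $Z_T$ starting at $x$ exactly when its trace lies in $x^{-1}T$. Given a forbidden set $\maB$ and an integer $\lambda$, we set
$$
\maB_T=\{\text{admissible words of length }\lambda\text{ which label a path in }Z_T\}.
$$

\begin{proposition}\label{Random}
Let $\varphi:\Lambda\to W_L\rtimes\Phi$ be $\ell$-separated for $\maB$, with $m(\maB)<1/4$. For every large enough integer $b$, there exist a refinement $\psi$ of $\varphi$ which is $\ell$-separated for $\maB$, an integer $\lambda\geq\ell$ and a subset $T\subset L_1$ such that:
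\begin{enumerate}
\item $Z$ is a simple graph, and $Z_T$ has a connected subgraph $Y$ containing the vertex $1$, of girth greater than $b$, with $e(Y)\geq\frac32v(Y)$;
\item $\maB\cup\maB_T$ is a forbidden set of mass less than $1/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $b$ larger than $\ell$ and than the lengths of the words of $\maB$. Put $C=7|L|^2$ and $\lambda=Cb$. Lemma \ref{Congruence} provides a good subgroup $N$ of index at most $2^\lambda$ with no non-trivial element of length at most $4b$. Let $\psi$ be the refinement of $\varphi$ by $(N,\maP_0)$. It is $\ell$-separated, and $|\Psi|\leq2^\lambda|\Phi|$. We first record three facts.

\begin{enumerate}
\item[(i)] A non-empty $2$-admissible word of length at most $4b$ labels no closed path of $Z$. Indeed, its image under $\varphi$ does not lie in $N$, by Lemma \ref{Straight}(1). In particular $Z$ is simple and $64$-regular.

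\item[(ii)] The $\psi$-trace of a $2$-admissible word of length at most $b$ has distinct terms. Indeed, its $\varphi$-walls are distinct and have length less than $2b$. They are therefore distinct modulo $N$, and cannot be $N$-conjugate.

\item[(iii)] A non-empty admissible word of length at most $b$ is determined by the last term of its $\psi$-trace. Indeed, if two such words $\delta\neq\delta'$ had the same last term, then as in (ii) their last $\varphi$-walls would be equal. But their last edges are distinct edges of one segment of the Cayley tree with $2$-admissible label. This contradicts Lemma \ref{Straight}(1).
\end{enumerate}

Now let $T$ contain each vertex of $L_1$ independently with probability $1/16$. The expected number of edges of $Z_T$ is $2|\Psi|$. By (ii), the expected number of paths in $Z_T$ with label in $\maB$ is $m(\maB)|\Psi|$. Delete one edge from each such path and call $Y_T$ the resulting graph. Then
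\begin{equation}\label{Edges}
\E\,e(Y_T)\geq\tfrac74|\Psi|.
\end{equation}
All the non-backtracking paths of $Y_T$ have admissible labels, so its girth exceeds $b$ by (i).

We next estimate the mass of $\maB_T$. Let $n(\gamma)$ be the number of distinct terms in the $\psi$-trace of $\gamma$. Fix an admissible word $\alpha$ with $|\alpha|\leq\lambda-b$, and let $A$ be the set of terms of its trace. Consider the words $\delta$ of length $b$ such that the concatenation $\alpha\delta$ is an admissible word. The last $b$ terms of the trace of $\alpha\delta$ are the translates by $\bar\alpha$ of those of $\delta$, and they are distinct by (ii). Let $j$ be the position, among these $b$ terms, of the last one which belongs to $A$, with $j=0$ if there is none. By (iii), there are at most $|A|+1\leq\lambda$ possibilities for the prefix of $\delta$ of length $j$, all values of $j$ taken together. Each such prefix has at most $64^{b-j}$ continuations, and $n(\alpha\delta)\geq n(\alpha)+b-j$. Hence
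$$
\sum_\delta16^{-n(\alpha\delta)}\leq\lambda\,4^b\,16^{-n(\alpha)}.
$$
Applying this $C$ times, we get $\sum_\gamma16^{-n(\gamma)}\leq\lambda^C4^\lambda$, the sum being over the admissible words of length $\lambda$. The path labelled $\gamma$ from a given vertex lies in $Z_T$ with probability $16^{-n(\gamma)}$. Therefore
\begin{equation}\label{Mass}
\E\,m(\maB_T)\leq16^{-\lambda}\,|\Psi|\,\lambda^C4^\lambda\leq|\Phi|\,\lambda^C\,2^{-\lambda},
\end{equation}
which tends to $0$ as $b\to\infty$.

So for $b$ large, the event $m(\maB_T)\geq1/4-m(\maB)$ has probability less than $1/128$. Since $e(Y_T)\leq32|\Psi|$, inequality \eqref{Edges} yields a set $T$ outside this event with $e(Y_T)\geq\frac32|\Psi|$. Some component $Y$ of $Y_T$ then satisfies $e(Y)\geq\frac32v(Y)$. Translating $T$ and $Y$ by an element of $\Psi$ does not change $\maB_T$, so we may assume that $Y$ contains $1$. Finally, $\maB_T$ is closed under inversion, and its words are admissible, of equal length, and longer than those of $\maB$. Thus $\maB\cup\maB_T$ is a forbidden set.
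\end{proof}

\subsection{Closing up a subgraph}

The next step adds commutation relations in order to make a cover of $Y$ finite, while keeping the marking separated.

\begin{proposition}\label{Closing}
In the situation of Proposition \ref{Random}, there exist an integer $\ell'$ and a refinement $\varphi'$ of $\psi$ such that:
\begin{enumerate}
\item $\varphi'$ takes finitely many values on the labels of the paths of $Y$ starting at $1$;
\item $\varphi'$ is $\ell'$-separated for $\maB'=\maB\cup\maB_T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\ell'=10(\lambda+\ell)+1$. Let $\maP$ consist of the singletons and edges of $L_1$ and of the $\Psi$-translates of $T$. Let $N\subset W_{L_1}$ be the good subgroup given by Lemma \ref{Products} for $n=4\ell'+2$. We define $\varphi':\Lambda\to W_{L'}\rtimes\Phi'$ as the refinement of $\psi$ by $(N,\maP)$.

(1) If $\gamma$ labels a path of $Y$ starting at $1$, then its $\psi$-trace lies in $T$. Its $\psi$-walls are thus of the form $yvy^{-1}$ with $y\in W_T$ and $v\in T$. Any two such reflections are related by \eqref{Relation}. Their classes therefore generate a finite abelian subgroup $A$ of $W_{L'}$, and $\varphi'(\gamma)\in A\,\Phi'$.

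(2) In this part, admissibility refers to $\maB'$. Consider a $2$-admissible word with $\psi$-trace $(v_i)$ and $\psi$-walls $(h_i)$. Passing to subwords, it suffices to check Definition \ref{Separated} for the pairs $[h_1],[h_j]$ with $0<j-1\leq2\ell'$. The element $h_1h_j$ is non-trivial by Lemma \ref{Straight}(1), and has length at most $4\ell'+2$. It is not in $N$, so $[h_1]\neq[h_j]$. This is (a).

Assume now that $j-1\geq\ell'$ and that $d_{L'}([h_1],[h_j])\leq2$. Then there exist a reflection $h$ and an element $\nu\in N$ such that $h_1\sim h\sim\nu h_j\nu^{-1}$. Put $u=v_1\cdots v_{j-1}$, so that $h_1=v_1$ and $h_j=uv_ju^{-1}$. Since conjugate vertices are equal, \eqref{Relation} reads
$$
v_1=xv_1x^{-1},\qquad (xy)c(xy)^{-1}=h=x'cx'^{-1},\qquad (x'y')v_j(x'y')^{-1}=(\nu u)v_j(\nu u)^{-1},
$$
where $c\in L_1$, $y\in W_P$, $y'\in W_{P'}$ and $P,P'\in\maP$. The centralizer of a vertex $v$ being $W_{\st(v)}$, we obtain
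$$
\nu u\ \in\ W_{\st(v_1)}\,W_P\,W_{\st(c)}\,W_{P'}\,W_{\st(v_j)}.
$$
By the choice of $N$, the element $u$ itself belongs to this product. As $j-1>5(2\lambda+2\ell)$, Lemma \ref{Straight}(2) shows that one of the five sets contains $2\lambda$ consecutive terms of the trace. Since $2\lambda>\ell$, two of these terms are at distance at least $3$ in $L_1$. The set is therefore not a star, an edge or a singleton, and it must be a translate of $T$.

The corresponding subword has length $2\lambda$ and is $2$-admissible, so it contains an admissible subword of length $\lambda$. The trace of the latter lies in a translate of $T$, hence this subword belongs to $\maB_T$. This contradicts its admissibility and proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{Groups}}

\subsubsection{The group $Q$}

Begin with the marking for which $L=S$ has no edges, $\Phi$ is trivial and $W_L=\Lambda$. Refine it by $(N,\maP_0)$, where $N$ has no non-trivial element of length at most $6$. The new graph has no edges, and any three consecutive terms of a trace are distinct. We thus have a marking $\varphi_0$ which is $1$-separated for the empty forbidden set.

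Propositions \ref{Random} and \ref{Closing}, applied in turn, now give markings
$$
\varphi_0,\ \psi_1,\ \varphi_1,\ \psi_2,\ \varphi_2,\ \ldots
$$
each of which refines the previous one. They also give subgraphs $Y_k$ of the graphs $Z_k$ attached to $\psi_k$, with girth greater than $k$ and $e(Y_k)\geq\frac32v(Y_k)$. Set
$$
Q=\Lambda\Big/\bigcap_{k}\ker\bar\varphi_k.
$$
This group is residually a finite $2$-group. By the inclusions of Lemma \ref{Refinement}, each $\bar\psi_k$ factors through $Q$, and each $\ker\varphi_k$ has trivial image in $Q$.

The first property shows that the Cayley graph of $(Q,S)$ covers the component of $1$ in $Z_k$. Let $X_k$ be the component of $1$ in the preimage of $Y_k$. Its vertices are the images in $Q$ of the labels of the paths of $Y_k$ starting at $1$. By the second property and Proposition \ref{Closing}(1), $X_k$ is finite. As a finite cover of $Y_k$, it has girth greater than $k$ and satisfies $e(X_k)\geq\frac32v(X_k)$. Hence $Q$ is not exact, by Lemma \ref{Girth}.

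\subsubsection{The abelian extension}

\begin{definition}[RFRS group \cite{Ag}]\label{RFRS}
A group $\Gamma$ is residually finite rationally solvable, or RFRS, if it has finite index normal subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ with trivial intersection, such that $\Gamma_{i+1}$ contains the kernel of $\Gamma_i\to H_1(\Gamma_i;\Q)$ for every $i$.
\end{definition}

Write $Q=F/R$ with $F$ free on $S$. We use a variant of the classical extension $F/[R,R]$, which also serves in \cite{Solid} to produce non-exact groups. Let $F_0=F$, and let $F_{i+1}$ be generated by $R$ and by the squares of the elements of $F_i$. These subgroups are normal of finite index, and their intersection is $R$ because $Q$ is residually a finite $2$-group. Set
$$
R^*=\bigcap_i\,[F_i,F_i],\qquad\Gamma=F/R^*,\qquad\Delta_i=F_i/R^*.
$$
We have $[R,R]\subset R^*\subset R$, so $\Gamma\to Q$ has abelian kernel. It follows that $C^*_rQ$ is a quotient of $C^*_r\Gamma$, and $\Gamma$ is not exact.

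Let $\Gamma_0=\Gamma$, and let $\Gamma_{i+1}$ be the set of elements of $\Gamma_i$ on which all homomorphisms $\Gamma_i\to\Z$ take even values. These are characteristic subgroups of finite index, and it only remains to see that their intersection is trivial. Since $H_1(\Delta_i;\Z)=H_1(F_i;\Z)$ is free abelian, an induction gives $\Gamma_i\subset\Delta_i$. For any homomorphism $\chi:\Delta_i\to\Z$, a second induction gives $\chi(\Gamma_{i+k})\subset2^k\Z$. An element of $\bigcap_k\Gamma_k$ thus lies in $[\Delta_i,\Delta_i]$ for all $i$, and is trivial. This completes the proof of Theorem \ref{Groups}. \qed

\section{Topologically free actions on surfaces}

In this section $\Gamma$ is a finitely generated group, surfaces carry an area form $\omega$, and all actions are smooth and preserve $\omega$. We first introduce a class of actions which is stable under the perturbations we need, and then apply the Baire theorem in its closure.

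\subsection{Integrable actions}

By an \emph{annulus} we mean an open set $A$ with coordinates $(x,y)\in\R/\Z\times I$, where $I$ is an open interval and $\omega=dx\wedge dy$. Every non-empty open set contains one. A \emph{band} in $A$ is a subset $\R/\Z\times J$ with $J\subset I$ a compact interval. A \emph{twist} of $A$ is a map
$$
\tau_f(x,y)=(x+f(y),y),\qquad f\in C^\infty(I,\R).
$$

\begin{definition}[Block]
A block for an action $\rho$ of $\Gamma$ is a quadruple $(A,N,\chi,\tau_f)$ made of an annulus, a finite index subgroup of $\Gamma$, an epimorphism $\chi:N\to\Z$ and a twist of $A$, such that
$$
\rho(g)|_A=\tau_f^{\chi(g)}\ \text{ for }g\in N,\qquad\rho(g)A\cap A=\emptyset\ \text{ for }g\notin N.
$$
\end{definition}

\begin{definition}[Integrable action]
A point is locally periodic if some finite index subgroup fixes pointwise one of its neighborhoods. It is quasi-periodic if it lies in a block, on a circle $\R/\Z\times\{y\}$ with $f(y)$ irrational. Points of either kind are called regular, and the action is integrable if the regular points are dense.
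\end{definition}

A single diffeomorphism is called integrable when the corresponding action of $\Z$ is. The set of regular points is invariant. It is dense in any block, since on an interval $f$ either takes irrational values or is a rational constant. In particular, twists are integrable. The trivial action is integrable as well.

\begin{lemma}\label{Stationary}
Let $z$ be a locally periodic point with stabilizer $\Gamma_z$. In any neighborhood of $z$, one can find an annulus $A$ which is fixed pointwise by a finite index subgroup $N\subset\Gamma_z$ and satisfies $\rho(g)A\cap A=\emptyset$ for $g\notin N$.
\end{lemma}

\begin{proof}
Let $N_0$ be a finite index subgroup fixing pointwise an open neighborhood $O$ of $z$. The restriction $\rho(g)|_O$ only depends on the coset $gN_0$. So each $z'\in O$ has a neighborhood which is disjoint from its images under all $g\notin\Gamma_{z'}$. In particular, the points near $z'$ have stabilizers contained in $\Gamma_{z'}$. Shrink $O$ so that all its points have stabilizers contained in $\Gamma_z$, and choose $z'\in O$ with minimal stabilizer $N$. All the points near $z'$ then have stabilizer $N$, and any small annulus near $z'$ is suitable.
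\end{proof}

\begin{lemma}[Substitution]\label{Substitution}
Let $(A,N,\chi,\tau)$ be a block for an integrable action $\rho$ on a closed surface, and let $K\subset A$ be a band. Let $\tau'$ be an integrable diffeomorphism of $A$ which equals $\tau$ outside $K$. Then there is an integrable action $\rho'$ such that
$$
\rho'(g)|_A=\tau'^{\,\chi(g)}\ \text{ for }g\in N,\qquad\rho'(g)A\cap A=\emptyset\ \text{ for }g\notin N.
$$
Moreover $\rho'$ tends to $\rho$ when $\tau'$ tends to $\tau$, the band $K$ being fixed.
\end{lemma}

\begin{proof}
Choose representatives $g_1=1,\ldots,g_k$ of $\Gamma/N$. The invariant open set $\rho(\Gamma)A$ is the disjoint union of the $\rho(g_a)A$. If $gg_a=g_bn$ with $n\in N$, set
$$
\rho'(g)=\rho(g_b)\circ\tau'^{\,\chi(n)}\circ\rho(g_a)^{-1}\quad\text{ on }\rho(g_a)A.
$$
This is an induced action, and with $\tau$ in place of $\tau'$ the formula gives $\rho$. The set $A\setminus K$ is invariant under $\tau$, so $\rho'$ agrees with $\rho$ outside the compact invariant set $\widehat K=\rho(\Gamma)K$. It therefore extends by $\rho$ to the whole surface, and it depends continuously on $\tau'$.

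A block $(A',e\Z,\,k\mapsto k/e,\,\tau'^{\,e})$ for $\tau'$ gives the block $(A',\chi^{-1}(e\Z),\chi/e,\tau'^{\,e})$ for $\rho'$. Likewise, a locally periodic point of $\tau'$ is one of $\rho'$. So the regular points of $\rho'$ are dense in $\rho(\Gamma)A$.

It remains to see that a point $z\notin\widehat K$ which is regular for $\rho$ is regular for $\rho'$. This is clear if $z$ is locally periodic. If $z$ is quasi-periodic, each point of its circle has $z$ in the closure of its $\rho$-orbit. The circle thus misses $\widehat K$, and a thin annulus around it is still a block for $\rho'$.
\end{proof}

\subsection{Periodic islands}

A smooth function which is locally constant on a dense open subset of an interval is constant. Each non-trivial perturbation by a compactly supported twist therefore creates an open set without locally periodic points. The following proposition allows us to continue the construction inside such a set.

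\begin{proposition}\label{Islands}
Let $\tau=\tau_f$ be a twist of an annulus $A$ and let $U\subset A$ be a non-empty open set. There exist a band $K$ and integrable diffeomorphisms $\tau_n$ of $A$, equal to $\tau$ outside $K$ and converging to $\tau$, each of which has a locally periodic point in $U$.
\end{proposition}

\begin{proof}
Suppose first that $f$ is constant near $y_0$ for some $(x_0,y_0)\in U$. Let $\kappa\in C_c^\infty(I)$ be equal to $1$ near $y_0$. The twists by $f+\epsilon_n\kappa$, with $\epsilon_n\to0$ and $f(y_0)+\epsilon_n$ rational, have the required properties.

Otherwise there is $z_0=(x_0,y_0)\in U$ such that $f'(y_0)\neq0$ and $f(y_0)$ is rational. Let $\sigma(x,y)=(x+f(y_0),y)$, a rotation of some finite order $p$, and put
$$
H(y)=\int_{y_0}^y\big(f(\eta)-f(y_0)\big)\,d\eta.
$$
Denoting by $\phi_H$ the time one map of the flow $\dot x=\partial_yH$, $\dot y=-\partial_xH$, we have $\tau=\sigma\circ\phi_H$. The critical point $y_0$ of $H$ is non-degenerate. So there are a local coordinate $Y=Y(y)$ and a sign $\varepsilon=\pm1$ with $H=\varepsilon Y^2/2$ near $y_0$. Setting $X=(x-x_0)/Y'(y)$, we obtain coordinates $(X,Y)$ centered at $z_0$ with $dX\wedge dY=\omega$.

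Choose a band $K$ containing $z_0$ in its interior. Choose also a $\sigma$-invariant smooth function $V$, supported in the interior of $K$ and equal to $X^2/2$ near $z_0$. We define
$$
H_n=H+\varepsilon\Big(\frac{2\pi}{n}\Big)^2V\qquad\text{ and }\qquad\tau_n=\sigma\circ\phi_{H_n}.
$$
The flow of $H_n$ preserves $K$, coincides with that of $H$ outside $K$, and commutes with $\sigma$. Clearly $\tau_n\to\tau$. Near $z_0$, this flow is a harmonic oscillator of period $n$. Hence $\tau_n^{pn}$ is the identity near $z_0$, and $z_0$ is locally periodic.

Let us check that $\tau_n$ is integrable. It is a twist on both components of $A\setminus K$. Let $O$ be a connected open subset of the interior of $K$. If $H_n$ is constant on $O$, then $\tau_n^p=\id$ on $O$. If not, Sard's theorem gives $z\in O$ such that $c=H_n(z)$ is a regular value of $H_n|_K$ which is not taken on the two boundary circles. For $\delta$ small, the set $K\cap H_n^{-1}(c-\delta,c+\delta)$ has finitely many components. By the theorem on action-angle variables \cite[\S 50]{Ar}, each of them is an annulus whose circles are the levels of $H_n$, and the flow rotates each circle at non-zero constant speed.

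The map $\tau_n$ preserves $H_n$ and $K$, so it permutes these annuli. Let $e$ be the period of the annulus $A'$ containing $z$. Then $\tau_n^e$ preserves each circle of $A'$ and commutes with all its rotations, so it is a twist of $A'$. Thus $A'$ is a block for $\tau_n$, and $O$ contains regular points.
\end{proof}

\subsection{Proof of Theorem \ref{Actions}}

Let $(\Gamma_i)$ be a chain as in Definition \ref{RFRS}, and let $\maD$ be the Polish group of area preserving diffeomorphisms of $\Sigma$. The space of actions $\Hom(\Gamma,\maD)$ is closed in a finite power of $\maD$.

\begin{proposition}\label{Deep}
Let $U\subset\Sigma$ be a non-empty open set and let $i\geq0$. Any integrable action is a limit of integrable actions having in $U$ a locally periodic point with stabilizer contained in $\Gamma_i$.
\end{proposition}

\begin{proof}
We argue by induction on $i$. The set $U$ either contains a locally periodic point or meets a block. So the case $i=0$ follows from Proposition \ref{Islands} and Lemma \ref{Substitution}.

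Let now $\rho$ be integrable, with a locally periodic point $z\in U$ such that $\Gamma_z\subset\Gamma_i$. Fix a non-zero homomorphism $\chi:\Gamma_i\to\Z$ and put $m=[\Gamma_i:\Gamma_{i+1}]$. Let $A\subset U$ and $N\subset\Gamma_z$ be given by Lemma \ref{Stationary}. Since $N$ has finite index, $\chi|_N$ is a non-zero integer multiple of an epimorphism $\chi_0:N\to\Z$, and $(A,N,\chi_0,\id)$ is a block. Let $\kappa\in C_c^\infty(I)$ be equal to $1$ near some $y_0$, and apply Lemma \ref{Substitution} to the twists by $\kappa/(mn)$. This gives integrable actions $\rho_n\to\rho$. For $\rho_n$, the points of the circle $y=y_0$ are locally periodic, with stabilizer
$$
\chi_0^{-1}(mn\Z)\ \subset\ \Gamma_z\cap\chi^{-1}(m\Z).
$$
We perform this operation successively for the elements $\chi_1,\ldots,\chi_r$ of a basis of $\Hom(\Gamma_i,\Z)$. The final stabilizer is contained in $\Gamma_i\cap\bigcap_a\chi_a^{-1}(m\Z)$. This subgroup lies in $\Gamma_{i+1}$, because $\Gamma_i/\Gamma_{i+1}$ is a quotient of order $m$ of the group $H_1(\Gamma_i;\Z)/\mathrm{torsion}\cong\Z^r$.
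\end{proof}

\begin{proof}[Proof of Theorem \ref{Actions}]
The closure $\mathcal I$ of the set of integrable actions is a Baire space which contains the trivial action. For $g\neq1$ and a non-empty open set $U$, the set
$$
\{\rho\in\mathcal I\ :\ \rho(g)|_U\neq\id\}
$$
is open in $\mathcal I$. It is dense by Proposition \ref{Deep}, applied with $i$ such that $g\notin\Gamma_i$. We intersect these sets over all $g\neq1$ and all $U$ in a countable basis, and obtain a dense subset of $\mathcal I$ made of topologically free actions.
\end{proof}

\section{The non-exact foliations}

We can now combine the two constructions. From here on, $\Gamma$ is the non-exact RFRS group of Theorem \ref{Groups}. Using Theorem \ref{Actions}, we fix a topologically free area preserving action of $\Gamma$ on $\T^2$, so close to the trivial one that the $64$ generators are isotopic to the identity. We set $\Pi=\Gamma*\langle t\rangle$ with $t$ of infinite order.

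\subsection{Minimal actions on tori}

The next lemma is an instance of the standard Baire argument for free products, compare \cite{Gh}.

\begin{lemma}\label{Free}
Let $\alpha$ be a minimal translation of $\T^2$. There exists an area preserving diffeomorphism $h$ of $\T^2$ such that the action of $\Pi$ defined by $t\mapsto h\alpha h^{-1}$ is topologically free.
\end{lemma}

\begin{proof}
The non-trivial elements of the two factors have nowhere dense fixed sets for any $h$. Any element of $\Pi$ which is not conjugate into a factor is conjugate to some
$$
w=g_nt^{k_n}\cdots g_1t^{k_1}\quad\text{ with }n\geq1,\ g_i\in\Gamma\setminus\{1\},\ k_i\neq0.
$$
Given $z_0\in\T^2$, the set of $h$ for which $wz_0\neq z_0$ is open. By the Baire theorem, with $z_0$ running over a countable dense set, it suffices to prove that it is dense.

Put $y_i=t^{k_i}z_{i-1}$ and $z_i=g_iy_i$. We make the points $z_0,y_1,z_1,\ldots,y_n,z_n$ distinct by successive small changes of $h$. Assume that they are distinct up to $z_{i-1}$, and let $\Omega$ be the set of those which precede $z_{i-1}$. This part of the sequence is unchanged when $h$ is replaced by $uh$, with $u$ supported away from $\Omega$.

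A small area preserving $u$ supported near $z_{i-1}$ moves $h^{-1}(z_{i-1})$ to any prescribed nearby point. We may thus arrange that $y_i\notin\Omega$. Also $y_i\neq z_{i-1}$, since $\alpha^{k_i}$ has no fixed point. A second small $u$, supported near $y_i$ and away from $\Omega\cup\{z_{i-1}\}$, moves $y_i$ to any prescribed nearby point. The fixed set of $g_i$ being nowhere dense, we may arrange that $g_iy_i\notin\Omega\cup\{z_{i-1},y_i\}$. This completes the induction.
\end{proof}

Given $q\geq2$, choose a minimal translation $\alpha\times\alpha'$ of $\T^q=\T^2\times\T^{q-2}$. Let $\Gamma$ act on the first factor, and let $t$ act by $h\alpha h^{-1}\times\alpha'$ with $h$ as in Lemma \ref{Free}. This action of $\Pi$ on $\T^q$ is smooth, volume preserving, minimal and topologically free.

\subsection{The suspension}

\begin{proof}[Proof of Theorem \ref{Main}]
The group $\pi_1B$ maps onto the free group of rank $65$, and hence onto $\Pi$. Let $\widehat B\to B$ be the corresponding Galois cover. We consider
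$$
M=(\widehat B\times\T^q)/\Pi,
$$
foliated by the images of the surfaces $\widehat B\times\{z\}$. The bundle $M\to B$ is pulled back from a bundle over a wedge of circles whose monodromies are isotopic to the identity. So $M$ is diffeomorphic to $B\times\T^q$. Item (1) holds because the action is minimal and preserves the volume.

The leaf through $z$ is $\widehat B/\Pi_z$, and its holonomy group is the group of germs at $z$ of the elements of the stabilizer $\Pi_z$. By topological freeness, distinct elements have distinct germs. Hence the holonomy cover of every leaf is $\widehat B$, and
$$
G=(\widehat B\times\widehat B\times\T^q)/\Pi.
$$
The diagonal action of $\Pi$ is free and proper, so $G$ is Hausdorff. This is item (2).

The restriction of $G$ to a fiber of $M\to B$, which is a complete transversal, is the transformation groupoid $\T^q\rtimes\Pi$. By \cite{HS}, the algebra $C^*(M,\maF)$ is therefore stably isomorphic to $C(\T^q)\rtimes_r\Pi$. The reduced crossed product of a minimal topologically free action is simple \cite{AS}. Ours is not exact, because of the inclusions
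$$
C^*_r\Gamma\subset C^*_r\Pi\subset C(\T^q)\rtimes_r\Pi.
$$
Together with \eqref{Implications}, this proves item (3).

Finally, for any Riemannian metric on $M$, the holonomy covers are quasi-isometric to $\Pi$. This group is not exact, and property A is invariant under quasi-isometry. This is item (4).
\end{proof}

\begin{remark}
By the Baire theorem, a generic point of $\T^q$ has trivial stabilizer. So a generic leaf of $\maF$ coincides with its holonomy cover and itself fails to have property A.
\end{remark}

\appendix

\section{Right-angled Coxeter groups}\label{AppendixA}

We use the following classical properties of $W=W_L$, for which we refer to \cite{Da}.
\begin{itemize}
\item A non-reduced expression contains two equal letters such that all the letters in between commute with them, and these two letters can be deleted.
\item Two reduced expressions of an element differ by exchanges of consecutive commuting letters.
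\item If $v_1\cdots v_n$ is reduced, the reflections $v_1\cdots v_{i-1}v_iv_{i-1}\cdots v_1$ are distinct.
\item Distinct vertices are not conjugate, and the centralizer of a vertex $v$ is $W_{\st(v)}$.
\end{itemize}
The length of $g\in W$ is denoted by $|g|$. The first lemma is Margulis' argument for the girth of congruence quotients \cite{Ma}.

\begin{lemma}\label{Congruence}
For any $b\geq1$, there is a good subgroup of $W$ of index at most $2^{7|L|^2b}$ which has no non-trivial element of length at most $4b$.
\end{lemma}

\begin{proof}
The Tits representation of $W$ on $\Z^L$ is faithful. A vertex $v$ sends $e_v$ to $-e_v$, fixes $e_u$ if $u$ is adjacent to $v$, and sends $e_u$ to $e_u+2e_v$ otherwise. Let $N$ be the kernel of its reduction modulo $2^{7b}$. It is invariant under the automorphisms of $L$. The generators are congruent to the identity modulo $2$, so $W/N$ is a $2$-group, of order at most $2^{7b|L|^2}$. They have norm at most $3$ on $\ell^1(L)$. Hence for $|g|\leq4b$, the entries of $g-1$ are bounded by $3^{4b}+1<2^{7b}$, and $g\in N$ forces $g=1$.
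\end{proof}

The second lemma relies on a Magnus type expansion, compare \cite{DK}. For related separability results in right-angled Artin groups, see \cite{Mi}.

\begin{lemma}\label{Products}
For any $n\geq1$, there is a good subgroup $N$ of $W$ such that, for all $u\in W$ with $|u|\leq n$ and all subsets $P_1,\ldots,P_k$ of $L$,
$$
u\in N\,W_{P_1}\cdots W_{P_k}\ \Longrightarrow\ u\in W_{P_1}\cdots W_{P_k}.
$$
In particular, $N$ has no non-trivial element of length at most $n$.
\end{lemma}

\begin{proof}
Consider the associative algebra over $\Z/2\Z$ with basis $(x_g)_{|g|\leq n}$, where $x_gx_h=x_{gh}$ if $|gh|=|g|+|h|\leq n$, and $x_gx_h=0$ otherwise. Its unit is $x_1$, and the other basis elements span a nilpotent ideal $J$. The elements $1+x_v$ are involutions which commute for adjacent vertices. They define a homomorphism $\mu$ from $W$ to the finite $2$-group $1+J$, and $N=\ker\mu$ is a good subgroup.

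If $|u|\leq n$, expanding a reduced expression shows that the coefficient of $x_u$ in $\mu(u)$ is $1$. On the other hand, $\mu(W_P)$ lies in the span of the $x_g$ with $g\in W_P$. So $\mu(W_{P_1}\cdots W_{P_k})$ lies in the span of the $x_g$ with $g\in W_{P_1}\cdots W_{P_k}$, and the implication follows. The last assertion is the case $k=1$, $P_1=\emptyset$.
\end{proof}

\section{Property A and girth}\label{AppendixB}

A finitely generated group $Q$ is exact if and only if it has property A, in the following form \cite{HR,Oz}. For each $\epsilon>0$, there exist $r$ and probability measures $(\xi_x)_{x\in Q}$ on $Q$, such that $\xi_x$ is supported in the ball $B(x,r)$ and $\|\xi_x-\xi_y\|_1\leq\epsilon$ whenever $x,y$ are adjacent in the Cayley graph. We need a version of Willett's theorem \cite{Wi} with a bound on the average degree.

\begin{lemma}\label{Girth}
Assume that the Cayley graph of $Q$ contains non-empty finite subgraphs $X$ of arbitrarily large girth with $e(X)\geq\frac32v(X)$. Then $Q$ is not exact.
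\end{lemma}

\begin{proof}
Suppose that $r$ and $(\xi_x)$ exist for $\epsilon=1/2$, and choose $X$ of girth greater than $|B(1,r)|$. For $z\in Q$ and $t>0$, the set $U=\{x\in X:\xi_x(z)>t\}$ is contained in $B(z,r)$, so it spans a forest in $X$. Denoting by $\partial U$ the set of edges of $X$ with exactly one end in $U$, we get
$$
\sum_{x\in U}\deg_X(x)\leq2|U|+|\partial U|.
$$
Integration in $t$ and summation over $z$ give
$$
2e(X)\leq2v(X)+\sum_{\{x,y\}\text{ edge of }X}\|\xi_x-\xi_y\|_1\leq\Big(\frac43+\frac12\Big)e(X),
$$
which is impossible.
\end{proof}

\end{document}
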